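\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Mostow rigidity for the pro-$p$ and prosolvable completions of special hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

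\begin{abstract}
We prove that closed hyperbolic 3-manifolds with compact special fundamental group are distinguished from one another by their finite solvable quotients: every isomorphism of prosolvable completions is induced by an isometry. If the manifolds fibre with monodromy unipotent modulo $p$, the same holds for every isomorphism of pro-$p$ completions that is integral on first homology. Every closed hyperbolic 3-manifold has finite covers of this kind for every $p$. We deduce that the pro-$p$ completion of such a cover has finite outer automorphism group, that its monodromy is determined by its action on the pro-$p$ surface group, and that homology cobordant manifolds of this kind are isometric.
\end{abstract}

\section{Introduction}

A central question about a group of geometric origin is how much of the geometry can be read from its finite quotients. Wilton and Zalesskii \cite{WZ} showed that the profinite completion detects the geometry of a 3-manifold. Zalesskii \cite{Z} extended several of their results to relatively hyperbolic virtually compact special groups, and described the finitely generated pro-$p$ subgroups of the completions. Liu \cite{L} proved that only finitely many hyperbolic 3-manifolds of finite volume share a profinite completion. Recently Xu \cite{X} (see also Hou \cite{Ho}) proved that the lattices $\Gamma$ of $PSL_2(\mathbb C)$ are distinguished from one another by their profinite completions, and that the completion has the same outer automorphism group as $\Gamma$.

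These rigidity theorems are about the full profinite completion. The aim of this paper is to show that, for special manifolds, the geometry is already contained in the solvable quotients, and even in the $p$-quotients for a single prime $p$.

\medskip
By a \emph{manifold} we always mean a closed orientable hyperbolic 3-manifold. We call $M$ \emph{special} if $\pi_1M$ is the fundamental group of a compact cube complex with a local isometry to the Salvetti complex of a right-angled Artin group. Every manifold has a special finite cover \cite{A2}, and finite covers of special manifolds are special. Some hypothesis of this kind is needed below, since a homology sphere has no non-trivial solvable quotients.

\begin{theorem}\label{solvable}
Let $M$ and $N$ be special manifolds. Every isomorphism between the prosolvable completions of $\pi_1M$ and $\pi_1N$ is induced, up to an inner automorphism, by an isometry $M\to N$.
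\end{theorem}

This implies that closed hyperbolic 3-manifolds are distinguished by their profinite completions (Remark \ref{recover}).

We say that $M$ is \emph{$p$-fibred} if it is given a fibration over the circle whose monodromy acts unipotently on the first homology of the fibre with coefficients in $\F_p$. Every fibred manifold has a $p$-fibred cyclic cover. So by \cite{A2} every manifold has, for every $p$, a finite cover that is special and $p$-fibred. A cyclic cover of a $p$-fibred manifold along the fibration has the same pro-$p$ completion if its degree is prime to $p$; this explains the form of (ii) in our main result.

\begin{theorem}\label{main}
Let $M$ and $N$ be special $p$-fibred manifolds and $\alpha$ an isomorphism between the pro-$p$ completions of $\pi_1M$ and $\pi_1N$.
\begin{enumerate}
\item[(i)] If $\alpha$ carries $H_1(M;\Z)/\mathrm{torsion}$ onto $H_1(N;\Z)/\mathrm{torsion}$, then, up to an inner automorphism, $\alpha$ is induced by an isometry $M\to N$.
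\item[(ii)] If $\alpha$ carries the closure of one fibre group onto the closure of the other, then, up to an inner automorphism, $\alpha$ is induced by an isometry between cyclic covers of $M$ and $N$ along the fibrations, of degrees prime to $p$.
\end{enumerate}
\end{theorem}

Part (ii) is a topological counterpart of Mochizuki's pro-$p$ anabelian theorem for curves \cite{Mo}, with the monodromy in the role of the Galois action. We do not prove that an arbitrary isomorphism of the pro-$p$ completions comes from a commensuration. We do prove that it is rational on homology, and this needs no hypothesis on the second group.

\begin{theorem}\label{rational}
Let $M$ be a special manifold and $\Delta$ a finitely generated group.
\begin{enumerate}
\item[(i)] If $M$ is $p$-fibred, every isomorphism between the pro-$p$ completions of $\pi_1M$ and $\Delta$ carries $H_1(M;\Q)$ onto $H_1(\Delta;\Q)$.
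\item[(ii)] Every isomorphism between their prosolvable completions carries $H_1(M;\Z)/\mathrm{torsion}$ onto $H_1(\Delta;\Z)/\mathrm{torsion}$.
\end{enumerate}
\end{theorem}

For the full profinite completions of two hyperbolic 3-manifolds, the corresponding statement is due to Liu \cite{L}, up to a scalar, and to Hanany \cite{Ha}.

\begin{corollary}\label{out}
The pro-$p$ completion of the fundamental group of a special $p$-fibred manifold has finite outer automorphism group.
\end{corollary}

\begin{corollary}\label{mcg}
Let $f$ and $g$ be pseudo-Anosov mapping classes of a closed surface with fundamental group $\Pi$, whose mapping tori are special and $p$-fibred. Let $\Pi_p$ be the pro-$p$ completion of $\Pi$. If $\beta\in\Out(\Pi_p)$ conjugates $f$ to $g$, then $\beta=g^sh$, where $s\in\Z_p$ and $h\in\Out(\Pi)$ conjugates $f$ to $g$.
\end{corollary}

\begin{corollary}\label{cobordism}
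Special $p$-fibred manifolds that are $\Z$-homology cobordant are isometric.
\end{corollary}

The proofs follow the general plan of the profinite case \cite{L,X,Ho}. Closed orbits of suspension flows are matched by twisted Lefschetz numbers, as in \cite{L}. A second fibration is used to move a matched orbit into the fibre, and the fibre is rebuilt from a filling pair of curves, as in \cite{Ho}. The detection of crossings of curves in the homology of covers comes from \cite{BZ}.

The separability theorems for 3-manifold groups on which this plan rests concern all finite quotients, so each step needs a new argument. In Section \ref{orbits} we use the cube complex to show that most closed orbits do not cancel in $p$-quotients. In Section \ref{structure} we recover the rational structure on homology from Ax's theorem on functional transcendence. In Section \ref{surfaces} we rebuild the surface using Whitney's theorem on graphic matroids. In Section \ref{fibred} we find a surviving orbit in the fibre by an argument on constant terms, in the spirit of the one-variable case of \cite{DK}.

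\section{Preliminaries}

Throughout, $\cC$ is either the class of finite $p$-groups or the class of finite solvable groups. We write $\wh\Lambda$ for the pro-$\cC$ completion of a group $\Lambda$, and $\Z_\cC$ for that of $\Z$. If $U$ is open in $\wh\Lambda$, then $\Lambda_U$ denotes its preimage in $\Lambda$, and $U$ is the pro-$\cC$ completion of $\Lambda_U$. The same subscript is used for covering spaces.

Let $M$ be special and $\Gamma=\pi_1M$. Then $\Gamma$ embeds in a right-angled Artin group. So it is residually $p$, and we regard it as a subgroup of $\wh\Gamma$. It also maps onto a non-abelian free group \cite{AM}, so $b_1(M)\geq2$. By \cite{KS}, $\Gamma$ has an RFRS tower of normal subgroups of $p$-power index. The cover constructed in the proof of Agol's fibring criterion \cite[Theorem 5.1]{A1} is taken from the given tower, and so we have the following.

\begin{theorem}\label{agol}
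Let $M$ be special and $0\neq\psi\in H^1(M;\Q)$. For every prime $p$ there is a regular cover of $p$-power degree in which the pull-back of $\psi$ lies in the closure of a fibred cone.
\end{theorem}

We call a fibration \emph{adapted} if $\cC$ is the class of solvable groups, or if $\cC$ is the class of $p$-groups and the fibration makes $M$ $p$-fibred. In the second case the monodromy generates a pro-$p$ group of automorphisms of $\wh\Pi$, where $\Pi$ is the fibre group. So in both cases $\wh\Gamma=\wh\Pi\rtimes\Z_\cC$, and the induced fibration of every $M_U$ is adapted. Recall that $\wh\Pi$ has trivial centre, and that $\Pi$ and $\wh\Pi$ have the same cohomology with coefficients in finite $\wh\Pi$-modules belonging to $\cC$.

\begin{lemma}\label{normalizer}
A closed orientable hyperbolic surface group $\Pi$ is its own normalizer in $\wh\Pi$. In particular $\Out(\Pi)$ embeds in $\Out(\wh\Pi)$.
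\end{lemma}

\begin{proof}
The group $\Pi$ is conjugacy $p$-separable \cite{P}. So an element of the normalizer preserves each conjugacy class of $\Pi$, and therefore acts as an inner automorphism \cite{Gr}. Now use that $\wh\Pi$ has trivial centre.
\end{proof}

We next recall twisted Alexander polynomials; see \cite{FV,Fr,J,L}. Let $M$ be a fibred manifold with $b_1(M)\geq2$. Put $A=H_1(M;\Z)/\mathrm{torsion}$ and $A_\Q=A\otimes\Q$, and let $[\gamma]\in A$ be the class of $\gamma\in\Gamma$. Let $\Omega$ be an algebraically closed field of characteristic zero and $\sigma:\Gamma\to GL_d(\Omega)$ a representation with finite image. Take the Fox matrix of a presentation of $\Gamma$ with $n$ generators, and apply $\gamma\mapsto\sigma(\gamma)[\gamma]$ to its entries. The greatest common divisor of the minors of size $(n-1)d$ of the resulting matrix is the \emph{twisted Alexander polynomial} $a_\sigma\in\Omega[A]$. It is defined up to a unit, and as $b_1(M)\geq 2$ it equals the Reidemeister torsion.

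Let $\psi$ be a primitive fibred class with fibre group $\Pi$, and choose $t\in\Gamma$ with $\psi(t)=1$. Let $\cO_\psi$ be the set of closed orbits of the suspension flow of the pseudo-Anosov monodromy, including multiply covered ones. Distinct elements of $\cO_\psi$ represent distinct conjugacy classes of $\Gamma$, and only finitely many have a given value of $\psi$. For $\gamma\in\cO_\psi$ let $w(\gamma)$ be its fixed point index divided by its multiplicity; this is never zero. The twisted Lefschetz formula says that
\begin{equation}\label{lefschetz}
\sum_{\gamma\in\cO_\psi,\ \psi(\gamma)=m}w(\gamma)\tr\sigma(\gamma)=\frac1m\sum_i(-1)^i\tr\big(t^m\mid H^i(\Pi,\sigma)\big).
\end{equation}
The polynomial $a_\sigma$ is non-zero, with a unique $\psi$-minimal term and a unique $\psi$-maximal term. The same then holds for its factors. Let $a^\psi_\sigma$ be $a_\sigma$ divided by its $\psi$-minimal term. Then
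\begin{equation}\label{zeta}
a_\sigma^\psi=\exp\sum_{\gamma\in\cO_\psi}w(\gamma)\tr\sigma(\gamma)\,[\gamma]=\prod_{i=0}^2\det(1-J_i^\sigma)^{(-1)^{i+1}}.
\end{equation}
Here the $J_i$ are matrices over $\Z\Gamma$, supported on $t\Pi$ and independent of $\sigma$, and $J_i^\sigma$ is the image of $J_i$ under $\gamma\mapsto\sigma(\gamma)[\gamma]$.

We use the following standard consequences. First, $a_{\sigma\oplus\tau}=a_\sigma a_\tau$. Secondly, if $\tau$ is a representation of a subgroup of finite index, then the image of $a_\tau$ in $\Omega[A]$ is $a_{\Ind\tau}$. Thirdly, write $a(z^\psi)$ for the image of $a$ under $h\mapsto z^{\psi(h)}$. The roots of $a_\sigma^\psi(z^\psi)$ are inverses of eigenvalues of $t$ on $H^1(\Pi,\sigma)$, so they are algebraic units.

Finally, for every real class $\psi$, the width of the Newton polytope of the untwisted polynomial $a_1$ in the direction $\psi$ is at most the Thurston norm $\|\psi\|$, with equality on the closure of each fibred cone \cite{Mc}. Under pull-back to a finite cover the Thurston norm is multiplied by the degree \cite{Ga}.

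\section{Closed orbits in $p$-quotients}\label{orbits}

In this section $M$ is special, $\psi$ is a primitive fibred class and $p$ is any prime. Closed orbits with indices of opposite signs might become conjugate in the pro-$p$ completion of $\Gamma$, and then cancel in (\ref{zeta}). Call $\gamma\in\cO_\psi$ \emph{essential} if $\sum w(\gamma')\neq0$, where $\gamma'$ runs over the elements of $\cO_\psi$ conjugate to $\gamma$ in the pro-$p$ completion.

\begin{lemma}\label{essential}
The classes of the essential orbits are not contained in a finite union of proper subspaces of $A_\Q$.
\end{lemma}

\begin{proof}
Let $X\to R$ be a local isometry to a Salvetti complex, with $X$ compact and $\pi_1X=\Gamma$. The fibre product of two copies of $X^{(1)}$ over $R^{(1)}$ is a finite graph. The fundamental group of its $j$-th component has two homomorphisms to $\Gamma$. They have the same kernel, because $\Gamma$ injects into $\pi_1R$. We obtain finitely many finitely generated subgroups $K_j\leq\Gamma$ and monomorphisms $\theta_j:K_j\to\Gamma$.

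Suppose that $\gamma,\gamma'\in\Gamma$ are conjugate in the pro-$p$ completion. Right-angled Artin groups are conjugacy $p$-separable \cite{T}, so $\gamma$ and $\gamma'$ are conjugate in $\pi_1R$. Cyclic permutations, cancellations and commutations of adjacent letters in the label of an edge loop of $X$ all lift to free homotopies in $X$. So shortest loops representing $\gamma$ and $\gamma'$ have cyclically reduced labels. These labels differ by cyclic permutations and commutations (see \cite{CGW}). Hence $\gamma$ and $\gamma'$ are represented by loops with the same label. This means that, for some $j$ and some $k\in K_j$, the element $\gamma$ is conjugate in $\Gamma$ to $k$, and $\gamma'$ to $\theta_j(k)$.

Call $j$ \emph{good} if $K_j$ has finite index and $\psi\theta_j=\psi$ on $K_j$. Then $\theta_j$ is an isomorphism between the groups of two finite covers of $M$ that preserves the fibrations. By the uniqueness of pseudo-Anosov representatives it is induced by a conjugacy of the monodromies. So if $\gamma,\gamma'\in\cO_\psi$ are related by a good $j$, they have the same index.

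For every other $j$ we find a finite index subgroup $\Gamma_j$ and a non-zero homomorphism $\eta_j:\Gamma_j\to\Z$ that kills each $k\in K_j\cap\Gamma_j$ with $\psi\theta_j(k)=\psi(k)$. If $K_j$ has finite index, take $\Gamma_j=K_j$ and $\eta_j=\psi\theta_j-\psi$. Otherwise $K_j$ is a virtual fibre or is geometrically finite (see \cite{AFW}). For a virtual fibre take the class of the fibration. If $K_j$ is geometrically finite, Klein combination gives a geometrically finite subgroup $K_j*\Z$ of $\Gamma$. This is a retract of a finite index subgroup $\Gamma_j$ (see \cite{HW,AFW}), and we compose the retraction with the projection to $\Z$.

Let $\Gamma_0$ be a normal subgroup of finite index contained in every $\Gamma_j$. The $\Gamma$-conjugates of the $\eta_j$ restrict to finitely many non-zero homomorphisms $\Gamma_0\to\Z$. Suppose $\gamma\in\cO_\psi$ lies in $\Gamma_0$ and is killed by none of them. If $\gamma'\in\cO_\psi$ is conjugate to $\gamma$ in the pro-$p$ completion, then $\psi(\gamma')=\psi(\gamma)$, so the two are related by a good $j$. All these orbits therefore have the same index, and $\gamma$ is essential.

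Now add to the list any finite set of non-zero homomorphisms $\Gamma\to\Z$. Some element of $\Gamma_0$ is killed by no member of the list, and this is witnessed in a finite quotient of $\Gamma$. It remains to note that $\cO_\psi$ meets every conjugacy class of every finite quotient. Indeed, closed paths in the transition graph of a Markov partition represent closed orbits. The lift of this graph to a finite regular cover is strongly connected, because the lifted flow is transitive.
\end{proof}

We normalize each irreducible factor $q$ of $a_\sigma$ to have $\psi$-minimal term $1$, and write $A_q\subseteq A_\Q$ for the span of its support. We call $q$ \emph{thick} if $\dim A_q\geq2$. Otherwise $q=1-\lambda x$, with $x\in A$ primitive and $\lambda$ an algebraic unit.

Suppose that the image of $\sigma$ is a $p$-group. Take $\Omega=\overline\Q_p$, and let $\m$ be the maximal ideal of its ring of integers. Modulo $\m$ all composition factors of $\sigma$ are trivial, so the determinants in (\ref{zeta}) show that
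\begin{equation}\label{congruence}
a_\sigma^\psi\equiv(a_1^\psi)^d\pmod\m .
\end{equation}

\begin{proposition}\label{thick}
The spaces $A_q$ span $A_\Q$, as $q$ runs over the thick factors of the polynomials $a_\sigma$ with $\sigma(\Gamma)$ a $p$-group.
\end{proposition}

\begin{proof}
Let $\gamma$ be essential. Characters of finite $p$-quotients separate any finitely many conjugacy classes of the pro-$p$ completion. So for some $\sigma$ the coefficient of $[\gamma]$ in $\log a_\sigma^\psi$ is non-zero. Since $\log q$ is supported in $A_q$, we get $[\gamma]\in A_q$ for some factor $q$.

If $q=1-\lambda x$, then by (\ref{congruence}) the segment $[0,x]$ is a Minkowski summand of a multiple of the Newton polytope of $a_1^\psi$ modulo $p$. Hence $x$ is parallel to an edge of this fixed polytope. So the essential classes lie in the union of finitely many lines and the span of the $A_q$ with $q$ thick. Now apply Lemma \ref{essential}.
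\end{proof}

\section{The rational structure on homology}\label{structure}

Let $M$ be special, with an adapted primitive fibred class $\varphi$. Let $\Delta$ be finitely generated, and identify $\wh\Gamma=\wh\Delta=G$. Let $H\cong\Z_\cC^b$ be the abelianization of $G$ modulo torsion, and $A,B\cong\Z^b$ the images of $\Gamma$ and $\Delta$ in $H$.

Fix a prime $p$ with $\Z/p\in\cC$ and put $\Omega=\overline\Q_p$. Let $\D$ be the group of continuous characters of $H$ with values in finite extensions of $\Q_p$. It is an open subgroup of both tori $T_A=\Hom(A,\Omega^\times)$ and $T_B=\Hom(B,\Omega^\times)$. It consists of the characters with values in $1+\m$ in the pro-$p$ case, and of those with unit values in the prosolvable case.

Let $W$ be a continuous representation of $G$ over a finite extension of $\Q_p$. A cocycle of $\Gamma$ or $\Delta$ in $W$ takes values in an invariant lattice $L$, and $L\rtimes G$ is a pro-$\cC$ group. So the cocycle extends to $G$, and
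\begin{equation}\label{cocycles}
Z^1(\Gamma,W)=Z^1(\Delta,W).
\end{equation}

\begin{lemma}\label{visible}
Suppose $\cC$ is the class of $p$-groups and $\sigma$ is a representation of a finite quotient of $G$. Then every irreducible factor $q$ of $a_\sigma$ vanishes at a point of $\D$.
\end{lemma}

\begin{proof}
The polynomial $q(z^\varphi)$ is not constant, since $q$ has unique $\varphi$-extreme terms. As the monodromy is unipotent, $a_1^\varphi(z^\varphi)$ is a power of $1-z$ modulo $p$. By (\ref{congruence}) the roots of $q(z^\varphi)$ lie in $1+\m$.
\end{proof}

We need the following form of Ax's theorem.

\begin{theorem}[{\cite[Theorem 3]{Ax}}]\label{ax}
Let $y_1,\dots,y_n\in\Omega[[z_1,\dots,z_r]]$ have zero constant term and be linearly independent over $\Q$. Then the field generated by the $y_i$ and the $\exp y_i$ has transcendence degree at least $n+\operatorname{rank}(\partial y_i/\partial z_j)$ over $\Omega$.
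\end{theorem}

Let $\sigma$ be a $d$-dimensional representation of a finite quotient of $G$. Let $q$ be a thick factor of $a_\sigma$, and $Y\subset T_A$ its zero set. The space $Z^1(\Gamma,\sigma\otimes\chi)$ is the kernel of the Fox matrix at $\chi$. Its dimension is $d$ on a non-empty Zariski open subset of $T_A$, and is greater than $d$ on $Y$. By (\ref{cocycles}), the Zariski closed set
\[
E=\{\chi\in T_B\mid \dim Z^1(\Delta,\sigma\otimes\chi)>d\}
\]
is a proper subset of $T_B$ and contains $Y\cap\D$.

\begin{lemma}\label{bialgebraic}
If $Y$ meets $\D$, then $A_q\subseteq B_\Q$ inside $H_p=H\otimes_{\Z_\cC}\Q_p$.
\end{lemma}

\begin{proof}
Smooth points are $p$-adically dense in $Y$. Choose a smooth point $\chi_0\in Y\cap\D$ and parametrize $Y$ near $\chi_0$ by analytic coordinates $z_1,\dots,z_{b-1}$. For $h\in H$ write $e_h=\chi(h)/\chi_0(h)=\exp\ell_h$, a power series in these coordinates. The map $h\mapsto\ell_h$ extends linearly to $H_p$.

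This map is injective. Indeed, suppose $\ell_x=0$ with $x\neq0$. Then every invariant vector field $\xi$ with $\xi(x)=0$ is tangent to $Y$, so $q$ divides $\xi q$. The support of $\xi q$ lies in that of $q$ and omits the origin, so $\xi q=0$. Thus all these $\xi$ vanish on $A_q$, which contradicts $\dim A_q\geq2$.

Let $C=A_\Q\cap B_\Q\subset H_p$ and $c=\dim_\Q C$. The space $A_\Q+B_\Q$ has dimension $2b-c$. By Theorem \ref{ax}, the series $\ell_h$ and $e_h$ with $h\in A\cup B$ generate a field of transcendence degree at least
\[
(2b-c)+(b-1)=3b-c-1.
\]
On the other hand, the $\ell_h$ span a vector space of dimension $b$. The $e_h$ with $h\in A$ generate the function field of $Y$, of transcendence degree $b-1$. Those with $h\in B$ generate a field of transcendence degree at most $b-1$, because $E\neq T_B$. Both of these fields contain the $e_h$ for $h$ in a lattice $C_0\leq A$ of $C$. If the $e_h$ for a basis of $C_0$ were algebraically independent, the total transcendence degree would be at most $b+2(b-1)-c=3b-c-2$.

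So some non-zero element of $\Omega[C_0]$ vanishes on $Y$, and is therefore divisible by $q$. Comparing Newton polytopes gives $A_q\subseteq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
(i) This follows from Proposition \ref{thick} and Lemmas \ref{visible} and \ref{bialgebraic}.

\medskip
(ii) In this case $A=H\cap A_\Q$ and $B=H\cap B_\Q$ in $H\otimes_\Z\Q$, so it suffices to prove $A_\Q=B_\Q$ there. This equality descends from open subgroups, so by Theorem \ref{agol} we may assume that $M$ is fibred.

Apply Proposition \ref{thick} with the prime $2$ to get finitely many thick factors $q$, defined over $\overline\Q$, whose spaces $A_q$ span $A_\Q$. Choose $p$ so large that each $q$ has integral coefficients and has irreducible reduction modulo $\m$, with the same support. Smooth points of the reduction $\overline Y$ of $Y$ lift to $Y\cap\D$. So $A_\Q=B_\Q$ inside $H_p$, by Lemma \ref{bialgebraic}. Thus for some $n\geq1$ there is a monomorphism $\theta:nA\to B$ such that $\theta x-x\in H$ has trivial $p$-component for all $x$. We must show that $\theta x=x$, and we may assume $x\in A_q$ for one of our $q$.

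Put $T=\Hom(nA,\Omega^\times)$. Let $Y'$ and $E'$ be the images of $Y$ and $E$ under the isogenies $T_A\to T$ and $T_B\to T$ given by the inclusion and by $\theta$. For $\chi\in\D$ define $\zeta_\chi\in T$ by $\zeta_\chi(y)=\chi(\theta y-y)$. This is a torsion point, which is multiplicative in $\chi$ and depends only on $\chi$ modulo $\m$.

Suppose $\chi$ reduces to a smooth point of $\overline Y$. The points of $Y$ with the same reduction are Zariski dense in $Y$ and lie in $E$. So $\zeta_\chi Y'$ is a component of $E'$. These $\zeta_\chi$ therefore lie in finitely many cosets of the stabilizer of $Y'$. The character $x\in A_q$ is trivial on the identity component of the stabilizer, so the roots of unity $\zeta_\chi(x)$ form a finite set.

The irreducible hypersurface $\overline Y$ is not a coset of a subtorus, so its smooth points generate $\Hom(A,\overline\F_p^\times)$. This group is divisible, and the homomorphism $\chi\mapsto\zeta_\chi(x)$ has finite image on it, so the homomorphism is trivial. Hence all the other components of $\theta x-x$ vanish too.
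\end{proof}

\section{Completions of surface groups}\label{surfaces}

Let $\Sigma$ be a closed orientable hyperbolic surface, $\Pi=\pi_1\Sigma$ and $D=\wh\Pi$. We represent curves by geodesics, and write $\bar a$ for the closure of $\langle a\rangle$ in $D$. Maximal cyclic subgroups of $\Pi$, and of free groups, are centralizers, and so are closed in the pro-$p$ topology. In this section $U$ is always an open normal subgroup of $D$.

Let $a$ be a non-separating simple closed curve, and let $\G_a(U)$ be the graph dual to its preimage in $\Sigma_U$. Its edge set is $U\backslash D/\bar a$, and $D$ acts transitively on its vertices and on its edges.

\begin{lemma}\label{whitney}
For all sufficiently small $U$ the graph $\G_a(U)$ is $3$-connected and has no loops. Whether two of its edges share a vertex is determined by $D$ and $\bar a$ alone.
\end{lemma}

\begin{proof}
Choose a simple closed curve disjoint from $a$ whose union with $a$ does not separate. The two curves define an epimorphism from $\Pi$ to the free group on $x,y$, mapping $\pi_1(\Sigma\setminus a)$ onto $\langle y\rangle$. A vertex of the Bass--Serre tree and three of its neighbours map to the cosets $\langle y\rangle$, $x\langle y\rangle$, $yx\langle y\rangle$, $y^2x\langle y\rangle$. These remain distinct in some finite $p$-quotient. So for small $U$ there are no loops and each vertex has at least three neighbours. A connected vertex-transitive graph with this property is $3$-connected \cite[Theorem 3.4.2]{GR}.

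The curve corresponding to the edge $Ug\bar a$ spans the image of $U\cap g\bar ag^{-1}$ in $H_1(U;\F_p)$. Removing a set of edges disconnects $\G_a(U)$ if and only if the classes of the corresponding curves are linearly dependent. So $D$ and $\bar a$ determine the matroid of the graph. By Whitney's theorem, every isomorphism between the matroids of loopless $3$-connected graphs comes from an isomorphism of the graphs \cite[Section 5.3]{O}.
\end{proof}

\begin{lemma}\label{cycle}
Let $b$ be a simple closed curve crossing $a$. There are arbitrarily small $U$ such that every component of the preimage of $b$ in $\Sigma_U$ runs once around a simple cycle of $\G_a(U)$.
\end{lemma}

\begin{proof}
Let $e_j\in\Pi/\langle a\rangle\subset D/\bar a$, for $j\in\Z$, be the successive lifts of $a$ crossed by the axis of $b$, with $be_j=e_{j+l}$. If $U_0$ is small, consecutive $e_j$ are distinct modulo $U_0$. A component of the preimage of $b$ then traces a reduced closed path $w^k$ in $\G_a(U_0)$, where $w$ is not a proper power. In the pro-$p$ case let $k'$ be the prime-to-$p$ part of $k$; it divides $l$. In the prosolvable case put $k'=1$.

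Since $\langle w\rangle$ is closed, $w$ lifts to a simple cycle in some $\cC$-cover of the graph. Take a deeper characteristic $\cC$-cover, in whose deck group the order of $w$ is divisible by $k/k'$. It is $\G_a(U)$ for some $U\leq U_0$, and each component of the preimage of $b$ runs $k'$ times around a simple cycle in it. So we are done unless we are in the pro-$p$ case and a fixed $k'>1$ occurs for arbitrarily small $U$.

Suppose this happens, and put $x=b^{1/k'}\in D$. For such a $U$ let $n$ be the order of $b$ in $D/U$, and write $1=un+vk'$. Modulo $U$ the sequence $(e_j)$ has period $nl/k'$, so
\[
e_{j+l/k'}\equiv e_{j+vl}=b^ve_j\equiv xe_j .
\]
Hence $xe_j=e_{j+l/k'}$ for all $j$. Let $a_0$ and $a_1$ generate the stabilizers of $e_0$ and $e_1$ in $\Pi$. Then $x=g_0a_0^r=g_1a_1^s$ with $g_0,g_1\in\Pi$ and $r,s\in\Z_p$.

Now choose $U$ such that $\G_a(U)$ is $3$-connected and $e_0,e_1$ are distinct in it. Let $m$ be the order of $a$ in $D/U$. Changing $g_0$ and $g_1$, we may assume $r,s\in m\Z_p$. Then $a_0^ra_1^{-s}\in\Pi_U$, so
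\[
\tfrac rm[a_0^m]-\tfrac sm[a_1^m]\in H_1(\Sigma_U;\Z).
\]
The two curves $a_0^m$ and $a_1^m$ are disjoint and their union does not separate $\Sigma_U$. So their classes are part of a basis, and $r\in\Z$. Thus $x\in\Pi$ and $b=x^{k'}$, which is impossible for a simple curve.
\end{proof}

Now let $\Pi'=\pi_1\Sigma'$ be a second closed orientable surface group in $D$ with $\wh{\Pi'}=D$.

\begin{proposition}\label{filling}
Let $(a,b)$ and $(a',b')$ be filling pairs of non-separating simple closed curves on $\Sigma$ and $\Sigma'$. If $\bar a$ is conjugate to $\bar a'$ and $\bar b$ is conjugate to $\bar b'$ in $D$, then $\Pi$ and $\Pi'$ are conjugate in $D$.
\end{proposition}

\begin{proof}
The preimage of $a\cup b$ in the universal cover is a connected graph $X$, whose vertices are the crossing points. Consider the $D$-graph $\X=D\times_\Pi X$, which is the inverse limit of the finite graphs $\Pi_U\backslash X$. As an abstract graph it is a disjoint union of copies of $X$, and the stabilizers of its components are the conjugates of $\Pi$. So it suffices to describe the vertices of $\X$ and their adjacency in terms of the $D$-sets $D/\bar a$ and $D/\bar b$ alone.

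A vertex of $\X$ determines a pair $(e,e')\in D/\bar a\times D/\bar b$. In the covers given by Lemma \ref{cycle}, a curve over $a$ and a curve over $b$ cross at most once. So the pair determines the vertex. The same lemma shows that the two curves defined by such a pair have non-zero intersection number in $H_1(U;\F_p)$ for arbitrarily small $U$. Any other pair defines disjoint curves for all small $U$, by compactness. The intersection form is dual to the cup product on $H^1(U;\F_p)$, so up to a scalar it depends only on $U$. This describes the vertices.

Two distinct vertices $(e_1,e')$ and $(e_2,e')$ are joined by an edge lying over $b$ if and only if $e_1$ and $e_2$ share a vertex of $\G_a(U)$ for all small $U$. Necessity is clear. For sufficiency, two edges of a simple cycle that share a vertex are consecutive; now use Lemma \ref{cycle} and compactness. By Lemma \ref{whitney} this condition does not depend on $\Pi$. Edges lying over $a$ are described in the same way.
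\end{proof}

\section{Fibred manifolds}\label{fibred}

In this section $M$ and $N$ are special, $\Gamma=\pi_1M$, $\Delta=\pi_1N$, and $\wh\Gamma=\wh\Delta=G$. For $U$ open in $G$, let $H(U)$ be its abelianization modulo torsion. If $\sigma$ is a representation of a finite quotient of $U$, we write $a^\Gamma_{U,\sigma}$ and $a^\Delta_{U,\sigma}$ for the twisted Alexander polynomials of $M_U$ and $N_U$. We regard both as elements of the abstract group ring $\Omega[H(U)]$, where $\Omega=\overline\Q_p$.

\begin{proposition}\label{aligned}
Suppose that $\varphi:G\to\Z_\cC$ restricts to an adapted primitive fibred class on both $\Gamma$ and $\Delta$. Then $\Gamma$ and $\Delta$ are conjugate in $G$.
\end{proposition}

\begin{proof}
Let $\Pi\leq\Gamma$ and $\Pi'\leq\Delta$ be the fibre groups. Then $D=\ker\varphi$ is the completion of both. By Theorem \ref{rational} we can identify $H^1(M_U;\Q)$ with $H^1(N_U;\Q)$ for every open $U$.

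\medskip
\emph{Step 1: $a^\Gamma_{U,\sigma}$ and $a^\Delta_{U,\sigma}$ agree up to a unit.}
For the fibrations of $M_U$ and $N_U$ given by $\varphi$, the right side of (\ref{lefschetz}) can be computed from the action of $U$ on the cohomology of $U\cap D$. So it is the same for both manifolds. Apply this to $\sigma\otimes\chi$ for all continuous characters $\chi$ of $H(U)$ of finite order. These characters separate the elements of $\Omega[H(U)]$, so the two series in (\ref{zeta}) coincide.

\medskip
\emph{Step 2: a second fibration.}
By Proposition \ref{thick} there is a $\sigma$ such that $a^\Gamma_{G,\sigma}$ has a thick factor. We keep the name $\sigma$ for its restrictions. Call a class $\psi\in H^1(M_U;\Q)$ \emph{oblique} if $a^\Gamma_{U,\sigma}$ has an irreducible factor $q$ such that the minimum of $\psi$ on the Newton polytope of $q$ is attained at neither of its two $\varphi$-extreme vertices. This is an open condition. Oblique classes exist for $U=G$, because the polytope of a thick factor has a third vertex.

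The condition persists on passing to an open subgroup $V\leq U$. Indeed, $\sigma$ is a summand of $\Ind_V^U\sigma$, so $q$ divides the image of some irreducible factor $q'$ of $a^\Gamma_{V,\sigma}$. The two $\varphi$-extreme terms of $q'$ survive in this image. If $\psi$ were minimal at one of them, the same would hold for the image, and hence for its factor $q$.

Apply Theorem \ref{agol} to $M$ and perturb the class. Then do the same for the corresponding cover of $N$. We obtain an open subgroup $V$ and an oblique class $\psi$ that is fibred for both $M_V$ and $N_V$. Let $P$ be $a^\Gamma_{V,\sigma}$ divided by its $\psi$-minimal term.

\medskip
\emph{Step 3: some $h$ with $\varphi(h)=0$ has non-zero coefficient in $\log P$.}
Write $H_1(M_V;\Z)/\mathrm{torsion}=A_0\times\langle u\rangle$, where $A_0$ is the kernel of $\varphi$. Let $F$ be the field of fractions of $\Omega[A_0]$, with the valuation $v$ given by the minimum of $\psi$ on the support. Extend $v$ to the algebraic closure, and to Laurent polynomials in $u$ by $v(u)=\psi(u)$.

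Since $v(P-1)>0$, the Newton polygon of $P\in F[u^{\pm1}]$ gives
\[
P=c\prod_i(1-\lambda_iu^{-1})\prod_j(1-\mu_j^{-1}u),\qquad v(\lambda_i)>v(u)>v(\mu_j),\quad v(c-1)>0 .
\]
The sum of the terms of $\log P$ with $\varphi(h)=0$ is $\log c$. Suppose that it vanishes. Then $c=1$, so $\prod_i\lambda_i$ is, up to sign, a coefficient of $P$ and lies in $F$. Averaging its valuation over the Galois group of the splitting field gives
\[
\sum_iv(\lambda_i)=\sum_i\bar v(\lambda_i),
\]
where $\bar v(\lambda)$ is the mean valuation of the conjugates of $\lambda$ over $F$. Each irreducible factor of $P$ contributes at least as much to the left side as to the right. It contributes strictly more if it has roots of both kinds. As $\psi$ is oblique, some factor does have roots of both kinds. This is a contradiction.

\medskip
\emph{Step 4: after conjugation, $\Pi\cap\Pi'\neq1$.}
Take $h$ from Step 3. By Step 1 and formula (\ref{zeta}) for $\psi$,
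\[
\sum_{[\gamma]=h}w(\gamma)\tr\tau(\gamma)=\sum_{[\delta]=h}w(\delta)\tr\tau(\delta)
\]
for every representation $\tau$ of a finite quotient of $V$. Here $\gamma$ and $\delta$ run over closed orbits of the flows of $\psi$ on $M_V$ and $N_V$. Both sums are finite, and they are non-zero for $\tau=\sigma$. So some $\gamma$ is conjugate in $V$ to some $\delta$. Both lie in $D$, as $\varphi(h)=0$. Replacing $\Delta$ by a conjugate, we may assume $1\neq\gamma\in\Pi\cap\Pi'$.

\medskip
\emph{Step 5: conclusion.}
Let $Z$ be the closure of $\langle\gamma\rangle$. The groups $\Pi\cap Z=\langle a\rangle$ and $\Pi'\cap Z=\langle a'\rangle$ are cyclic, dense in $Z$, and closed in $\Pi$ and $\Pi'$ respectively. So there is an open subgroup $D_1$ of $D$ containing $Z$ such that $a$ and $a'$ are simple in the corresponding covers of the fibres. If $a$ separates, pass to a further cyclic cover of degree $p$ that is non-trivial on both sides. Then $Z$ has non-zero image in $H_1(D_1;\F_p)$, and both curves are non-separating.

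Choose $t\in\Gamma$ and $t'\in\Delta$ with $\varphi(t)=\varphi(t')=1$. For all sufficiently divisible $m$, the element $t^m$ normalizes $D_1$ and $t'^{\,m}\in D_1t^m$. Put $b=t^mat^{-m}$ and $b'=t'^{\,m}a't'^{\,-m}$. Then $\bar b$ and $\bar b'$ are conjugate in $D_1$. The monodromies are pseudo-Anosov, so for large $m$ both $(a,b)$ and $(a',b')$ fill \cite{MM}. By Proposition \ref{filling}, after a further conjugation we have $\Pi\cap D_1=\Pi'\cap D_1$.

Let $D_2\leq D_1$ be open and normal in $D$. We have $D=\Pi D_2=\Pi'D_2$. So by Lemma \ref{normalizer}, both $\Pi$ and $\Pi'$ equal the normalizer in $D$ of $\Pi\cap D_2=\Pi'\cap D_2$. Finally, $t't^{-1}\in D$ normalizes $\Pi=\Pi'$, so it lies in $\Pi$. Hence $\Gamma=\Delta$.
\end{proof}

We are now ready to prove the main theorems. We identify the two completions by the given isomorphism. By Mostow rigidity, it is enough to show that the groups concerned are conjugate in $G$.

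\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi$ and $\varphi'$ be the given primitive fibred classes of $M$ and $N$.

\medskip
(ii) They have the same kernel in $G$, so $\varphi=\mu\varphi'$ with $\mu\in\Z_p^\times$. By Theorem \ref{rational}, $\mu=\pm k/k'$ with $k,k'$ positive integers prime to $p$. The cyclic covers of $M$ and $N$ of degrees $k$ and $k'$ again have completion $G$. Proposition \ref{aligned} applies to them, with the class $\varphi/k=\pm\varphi'/k'$.

\medskip
(i) Now $\Gamma$ and $\Delta$ have the same image $A$ in $H(G)$. By Proposition \ref{aligned} it suffices to show that $\varphi$ is an adapted fibred class of $N$.

We first show that $a^\Gamma_{G,\sigma}$ and $a^\Delta_{G,\sigma}$ agree up to a unit. For $\Lambda=\Gamma$ or $\Delta$, let $L^\Lambda$ be the $\Omega[A]$-module presented by the twisted Fox matrix. It represents the functor $W\mapsto Z^1(\Lambda,\sigma\otimes W)$, and $a^\Lambda_{G,\sigma}$ is the greatest common divisor of its $d$-th Fitting ideal. A module $W$ of finite length supported at a point $\chi\in\D$ is a continuous representation of $G$. So by (\ref{cocycles}) the completions of $L^\Gamma$ and $L^\Delta$ at $\chi$ are isomorphic, and their Fitting ideals agree in the local ring at $\chi$. By Lemma \ref{visible}, every irreducible factor of either polynomial vanishes at some such $\chi$. It therefore has the same multiplicity in both.

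Next let $V$ be open. Put $P=a^\Gamma_{V,1}$, normalized with respect to $\varphi$, and $P'=a^\Delta_{V,1}$. Let $\ell$ be the sum of the $\varphi$-minimal terms of $P'$. Let $\chi$ be a continuous character of $H(V)$ of finite order. The previous paragraph, with $\sigma=\Ind\chi$, shows that the images of $P$ and $P'$ under $h\mapsto\chi(h)z^{\varphi(h)}$ agree up to a unit of $\Omega[z^{\pm1}]$. If $\chi(\ell)\neq0$, this unit is the image of $\ell$. So every such $\chi$ kills $\ell\cdot(P'-\ell P)$, and hence $P'=\ell P$. By symmetry $P'$ divides $P$. Thus $a^\Gamma_{V,1}$ and $a^\Delta_{V,1}$ have the same Newton polytope up to translation, for every $V$. Here we identify rational homology by Theorem \ref{rational}.

By Theorem \ref{agol}, $\varphi$ lies in the closure of a fibred cone of some $N_V$. Suppose it lies on the boundary. Then there are rational classes $\psi$ in this open cone and $\psi'$ in a different open top-dimensional Thurston cone of $N_V$, both of which lie in the fibred cone of $M_V$ containing $\varphi$. Choose $V'\leq V$ such that $\psi'$ lies in the closure of a fibred cone of $N_{V'}$. The width of the common Newton polytope for $V'$ is at most the Thurston norm of $N_{V'}$, with equality at $\psi$ and $\psi'$. It is also linear on the fibred cone of $M_{V'}$. Hence $\|\psi+\psi'\|=\|\psi\|+\|\psi'\|$ in $N_{V'}$, and so in $N_V$. This is impossible for classes in different open top-dimensional cones.

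So $\varphi$ is fibred in $N_V$, and therefore in $N$. Since $a^\Gamma_{G,1}$ and $a^\Delta_{G,1}$ agree, the two monodromies of $\varphi$ have the same characteristic polynomial on first homology. Thus $\varphi$ is adapted for $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solvable}]
By Theorem \ref{rational}, $\Gamma_U$ and $\Delta_U$ have the same image in $H(U)$ for all open $U$. Two applications of Theorem \ref{agol}, as in Step 2 above, give an open normal subgroup $U$ and a primitive class $\varphi$ that is fibred for both $M_U$ and $N_U$. By Proposition \ref{aligned} we may assume $\Gamma_U=\Delta_U$. We claim that $\Gamma_U$ is its own normalizer in $U$. As $G=\Gamma U=\Delta U$, it then follows that both $\Gamma$ and $\Delta$ equal the normalizer of $\Gamma_U$ in $G$.

Write $\Gamma_U=\Pi\rtimes\langle t\rangle$. For each prime $p$, some power of $t$ generates a pro-$p$ subgroup of $\Out(\Pi_p)$, which is infinite by Lemma \ref{normalizer}. So a central element of $U$ is killed by every component of $\varphi$. It therefore lies in the centre of $\wh\Pi$ and is trivial.

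Now let $y\in U$ normalize $\Gamma_U$. Since $\Out(\Gamma_U)$ is finite and $U$ has trivial centre, a positive power of $y$ lies in $\Gamma_U$. Hence $\varphi(y)\in\Q\cap\Z_\cC=\Z$. Then $yt^{-\varphi(y)}\in\wh\Pi$ normalizes $\Pi$, and Lemma \ref{normalizer} gives $y\in\Gamma_U$.
\end{proof}

\begin{remark}\label{recover}
Suppose that arbitrary manifolds $M$ and $N$ have the same profinite completion $G$. Choose an open normal subgroup $U$ such that $M_U$ and $N_U$ are special and fibred. Factor $G$ by the kernel of the maximal prosolvable quotient of $U$. By Theorem \ref{solvable} we may assume $\Gamma_U=\Delta_U$ in the quotient. As in the last proof, $\Gamma$ and $\Delta$ are both the normalizer of this group, so $M$ and $N$ are isometric.
\end{remark}

\begin{proof}[Proof of Corollary \ref{out}]
The automorphism group of $G$ is profinite. By Theorem \ref{rational} its image in $GL(H(G))$ is countable, and so is finite. By Theorem \ref{main}(i), an automorphism acting trivially on $H(G)$ is induced, up to an inner automorphism, by one of the finitely many isometries of $M$.
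\end{proof}

\begin{proof}[Proof of Corollary \ref{mcg}]
A representative of $\beta$ extends to an isomorphism between the pro-$p$ completions of the two mapping torus groups, compatible with their maps to $\Z_p$. By Proposition \ref{aligned} it is an isomorphism of the discrete groups followed by an inner automorphism. Now restrict to $\Pi_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cobordism}]
By Stallings' theorem \cite{St}, the inclusions of the two manifolds in a homology cobordism induce isomorphisms of all lower central quotients, and hence of pro-$p$ completions. The resulting isomorphism satisfies the hypothesis of Theorem \ref{main}(i).
\end{proof}

\end{document}
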